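\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Rc}{{\mathcal R}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HL}{{\rm HL}}
\newcommand{\DR}{{\rm DR}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\rd}{{\rm rd}}
\newcommand{\md}{{\rm mod}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dd}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
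\newcommand{\la}{\lambda}
\newcommand{\Xh}{\widehat{X}}
\newcommand{\iR}{\sqrt{-1}\,\R}
\newcommand{\ms}{\par\medskip}
\newcommand{\msn}{\par\medskip\noindent}
\newcommand{\bsn}{\par\bigskip\noindent}
\newcommand{\sect}[1]{\par\bigskip\bigskip\centerline{\bf #1}\nopagebreak\bsn}
\begin{document}
\title[Irregular holonomic $\D$-modules on K\"ahler manifolds]{Decomposition theorem for irregular holonomic $\D$-modules on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the hard Lefschetz and decomposition theorems for direct images of polarized wild pure twistor $\D$-modules under proper K\"ahler morphisms. We also show that, on a compact K\"ahler manifold, the purely imaginary ones give exactly the semisimple holonomic $\D$-modules. Kashiwara's conjecture on direct images follows for compact K\"ahler manifolds, with no assumption of regularity or projectivity.
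\end{abstract}
\maketitle
\centerline{\bf Introduction}
\bsn
For proper K\"ahler morphisms, the decomposition and hard Lefschetz theorems were proved by Saito for constant Hodge modules \cite{Sa2}, \cite{Sa3}, and by Mochizuki for all {\it regular} polarized pure twistor $\D$-modules \cite[Thm.\,1.7]{Mo5}; see also \cite{SZ} for the absolute case. With irregular singularities they are known for {\it projective} morphisms \cite{Mo2}, where Lefschetz pencils reduce the analysis to curves. In this paper we allow irregular singularities and non-projective morphisms at the same time. Let $A$ be $\C$ or $\iR$.
\msn
{\bf Theorem 1.} {\it Let $f:X\to Y$ be a morphism of complex manifolds, and $\ell$ the class of a closed real $(1,1)$-form on $X$ which, locally on $Y$, becomes K\"ahler after adding the pullback of a K\"ahler form of $Y$. Let $\T$ be a polarized $A$-wild pure twistor $\D$-module of weight $w$ on $X$ whose support is proper over $Y$. Then $f^j_\dagger\T$ is an $A$-wild pure twistor $\D$-module of weight $w+j$ for each $j\in\Z$, the morphisms
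$$\ell^k:f^{-k}_\dagger\T\longrightarrow f^k_\dagger\T\,(k)\qquad(k>0)\leqno(1)$$
are isomorphisms, and the induced pairings polarize the primitive parts.}
\ms
The signs are those of the projective case. The situation of \cite[Thm.\,1]{Sa3} corresponds to the trivial harmonic bundle, and that of \cite{Mo5} to tame ones.

To apply Theorem~1 to $\D$-modules one needs harmonic metrics. The next theorem is due to Mochizuki for projective $X$ \cite[\S19.4]{Mo2}. His proof restricts to ample curves and surfaces, so a different one is required here.
\msn
{\bf Theorem 2.} {\it A holonomic $\D$-module on a compact K\"ahler manifold is semisimple if and only if it underlies a polarizable $\iR$-wild pure twistor $\D$-module.}
\ms
Earlier existence theorems for harmonic metrics include \cite{Co} for smooth flat bundles, \cite{JZ}, \cite{Mo1} for regular singularities, and \cite{Sab1}, \cite{BB} for irregular connections on curves. Regular parabolic Higgs sheaves on compact K\"ahler manifolds are treated in \cite{JL}. Combining the two theorems, we get the K\"ahler version of Kashiwara's conjecture on direct images \cite{Ka}.
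\msn
{\bf Theorem 3.} {\it Let $f:X\to Y$ be a morphism of compact K\"ahler manifolds, and $M$ a semisimple holonomic $\D_X$-module. Then the $\Hc^jf_+M$ are semisimple,
$$f_+M\cong\bigoplus_j\,(\Hc^jf_+M)[-j],\leqno(2)$$
and $\ell^k:\Hc^{-k}f_+M\to\Hc^kf_+M$ is bijective for every K\"ahler class $\ell$ on $X$ and $k>0$.}
\ms
Three points enter the proof of Theorem~1. First, the hard Lefschetz property descends along blow-ups by deformation to the normal cone. This uses no restriction or Gysin morphisms, and so avoids the difficulty described in \cite[2.3]{Sa3}. Second, an irregular singularity forces a suitable cover of the support to have a nontrivial fibration. By induction on the dimension, this gives the theorem for {\it one} K\"ahler class. Third, we prove an $L^2$ Poincar\'e lemma for wild harmonic bundles in any dimension, at a generic value of the twistor parameter. This is enough to pass to {\it all} K\"ahler classes. We rely throughout on the local theory of wild harmonic bundles \cite{Mo2} and on the tame case \cite{Mo5}.

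Section 1 treats the descent along blow-ups, and Section 2 the $L^2$ Poincar\'e lemma. Theorem~1 is proved in Section 3. In Section 4 we construct harmonic metrics and deduce Theorems 2 and 3.

\sect{1. Descent along blow-ups}
In this section we recall the formal part of the theory, and show that in the absolute case of Theorem~1 one may replace the support by a blow-up.
\msn
{\bf 1.1.~Wild twistor $\D$-modules.} By a {\it polarized module} we mean a polarized $A$-wild pure twistor $\D$-module \cite[Ch.\,17]{Mo2}. Tate twists are omitted. We write $\HL(f,\T,\ell)$ for the conclusion of Theorem~1. If $Y$ is a point, we write $\HL(\T,\ell)$ and $H^j(X,\T):=f^j_\dagger\T$. These properties pass to orthogonal direct factors and are compatible with closed embeddings. Theorem~1 is local on $Y$, and classes coming from $Y$ act locally by zero. So we may assume that $\ell$ is a K\"ahler class, and we may replace $X$ by a neighborhood of the support. We use the following known results.
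\msn
(T1) $\HL(f,\T,\ell)$ holds if $f$ is projective and $\ell$ is the class of a relatively ample line bundle \cite[Ch.\,18]{Mo2}.
\msn
(T2) Polarized modules decompose by strict support. Those with strict support $Z$ correspond to $A$-wild harmonic bundles defined generically on $Z$ \cite[\S19.1]{Mo2}. Suppose a projective morphism $\pi$ induces a generically finite surjection $Z'\to Z$ of irreducible subvarieties. Pulling back the harmonic bundle of $\T$ gives a polarized module $\T'$ with strict support $Z'$, called the {\it transform} of $\T$. Then $\T$ is an orthogonal direct factor of $\pi^0_\dagger\T'$, up to a positive multiple of the polarization.
\msn
(T3) Let $g$ be a function on $Y$ such that $gf$ does not vanish identically on the strict support of $\T$. The {\it graded pieces of $\T$ along $gf$} are the primitive parts of the monodromy-graded nearby and vanishing cycles, including those with ramified exponential twists. Assume that $\HL(f,\cdot\,,\ell)$ holds for all of them. Then, near $g^{-1}(0)$, the $f^j_\dagger\T$ are strict and strictly S-decomposable along $g$. Moreover the monodromy-graded nearby and vanishing cycles of $\bigoplus_jf^j_\dagger\T$ along $g$ are polarized bigraded Lefschetz modules for $\ell$ and the logarithm $N$ of the monodromy.
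\msn
(T4) Consequently, if Theorem~1 holds for supports of dimension $<n$, then it holds when $\T$ has strict support $Z$ of dimension $n$ and $f(Z)$ is not a point.
\ms
The last two statements are the inductive step of Saito \cite[5.3.4]{Sa1}, in the form of \cite[\S6.3]{Sab2}, \cite[Ch.\,18]{Mo2}. They follow from the compatibility of the $V$-filtration with proper direct images and the degeneration of the weight spectral sequence. About $\ell$ they use only that it is the class of a closed real $(1,1)$-form; compare \cite{Sa2}, \cite{Mo5}.
\msn
{\bf 1.2.~Compositions.} The following limit argument is of a familiar type, see \cite{Sa2}, \cite{dCM}.
\msn
{\bf Lemma 1.2.} {\it Let $\T$ have compact support. Assume $\HL(f,\T,\eta)$, and assume $\HL(\cdot\,,\ell)$ for the primitive parts of the $f^j_\dagger\T$. Then $\HL(\T,f^*\ell+\ep\eta)$ holds for $0<\ep\ll1$.}
\msn
{\it Proof.} The Leray spectral sequence degenerates by \cite{De}. So $H^k(X,\T)$ has an increasing filtration with $\Gr_j=H^{k-j}(Y,f^j_\dagger\T)$, and is pure of weight $w+k$. The class $f^*\ell$ preserves the filtration, and $\eta$ shifts it by $2$. The $j$-th and $j'$-th steps are orthogonal for $j+j'<0$. By hypothesis the graded object is a polarized bigraded Lefschetz structure. It is therefore polarized with respect to $\Gr\,\ell+\Gr\,\eta$, see \cite[\S2.1]{Sab2}.

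Split the filtration in the category of pure twistor structures, and let $\sigma_\ep$ act on $\Gr_j$ by $\ep^{j/2}$. As $\ep\to0$, the operator $\sigma_\ep^{-1}(f^*\ell+\ep\eta)\sigma_\ep$ tends to $\Gr\,\ell+\Gr\,\eta$, and the pullback of the pairing by $\sigma_\ep$ tends to the graded pairing. The assertion follows, since it is an open condition.
\msn
{\bf 1.3.~Deformation to the normal cone.} Let $\T$ have compact strict support $Z\subset X$ of dimension $n$. We say that $\T$ is {\it Lefschetz} if $\HL(\T,\ell)$ holds for every K\"ahler class $\ell$ on any neighborhood of $Z$.
\msn
{\bf Proposition 1.3.} {\it Assume Theorem~$1$ for supports of dimension $<n$. Let $C\subsetneq Z$ be a closed submanifold of $X$, and $X_1$ the blow-up of $X$ along $C$. If the transform $\T_1$ of $\T$ on $X_1$ is Lefschetz, then so is $\T$.}
\msn
{\it Proof.} Let $\ell$ be a K\"ahler class, and $\Delta$ a disk with coordinate $t$. Let $\mu:\X\to X\times\Delta$ be the blow-up along $C\times\{0\}$, with exceptional divisor $P$. The fiber of $g:\X\to\Delta$ over $0$ is $X_1\cup P$. Let $\T_\X$ be the transform of the pullback of $\T$ to $X\times\Delta$, and put $\ell_\ep:=\ell-\ep[P]$.

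Decompose the graded pieces of $\T_\X$ along $g$ by strict support. Only finitely many factors occur, by compactness. Outside $P$ the family is a product, so the only factor not supported in $P$ is $\T_1$. For small $\ep>0$ the class $\ell_\ep|_{X_1}$ is K\"ahler near the support of $\T_1$. Hence $\HL(\T_1,\ell_\ep)$ holds.

Let $\T'$ be a factor supported in $P$. We have $\HL(\mu,\T',-[P])$ by (T1). The $\mu^j_\dagger\T'$ are supported in $C\times\{0\}$, which has dimension $<n$. So Lemma~1.2 gives $\HL(\T',\ell_\ep)$ for small $\ep$.

We can now apply (T3) to $g$, $\ell_\ep$ and the function $t$. After inverting $t$, the module $g^j_\dagger\T_\X$ is the constant family with fiber $H^j(X,\T)$, compatibly with the pairings, and $\ell_\ep$ acts as $\ell$. Nearby cycles depend only on this localization. Thus the unipotent nearby cycles are $H^j(X,\T)$ with $N=0$, and (T3) gives $\HL(\T,\ell)$. This proves the proposition.
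\msn
{\bf Remark 1.3.} The same proof applies to polarizable Hodge modules. The sign condition which is delicate in \cite[2.2--3]{Sa3} is here supplied by the polarization of the nearby cycles.

\sect{2. $L^2$-complexes of wild harmonic bundles}
In this section we compute the $L^2$-complex at a generic value of the twistor parameter, by induction on the number of irregular values. For curves see \cite{Zu}, \cite{Mo2}.
\msn
{\bf 2.1.~Statement.} Let $X$ be a complex manifold of dimension $n$, and $H$ a divisor with simple normal crossings. Let $(E,\db_E,\theta,h)$ be an unramifiedly good wild harmonic bundle on $U:=X\setminus H$, with associated twistor module $\T$. Fix a {\it generic} $\la\in\C^*$, that is, one outside the countable set determined by the KMS-spectra. Let $L$ be the local system of the flat connection $\db_E+\dd_E+\la^{-1}\theta+\la\theta^\dagger$, and $M^\la$ the $\D$-module obtained by specializing $\T$ at $\la$.

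Let $\A=\A(L)$ be the complex of sheaves on $X$ of $L$-valued forms $\alpha$ such that $\alpha$ and $d\alpha$ are locally $L^2$, for $h$ and a metric of Poincar\'e type.
\msn
{\bf Theorem 2.1.} {\it There is an isomorphism $\A[n]\cong\DR(M^\la)$ in the derived category.}
\ms
We use the following three inputs.
\msn
(L1) If $E$ is tame, $\A[n]$ is the intersection complex of $L$. See \cite{CKS}, \cite{KK} for variations of Hodge structure, and \cite[Thm.\,1.3]{Mo5} in general.
\msn
(L2) On the real blow-up of $X$ along the components of $H$, let $L^\rd\subset L^\md$ be the sheaves of flat sections with rapid decay and with moderate growth. They have fine resolutions $\Cc^\rd\subset\Cc^\md$, by smooth forms with rapid decay and by moderate currents. We use the same symbols for their direct images. On $X$, the complexes $\Cc^\rd[n]$ and $\Cc^\md[n]$ are perverse, and $\DR(M^\la)$ is the image of the first in the second.

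Indeed, the holomorphic sections of moderate growth form a good meromorphic flat bundle $V$, and the above morphism is the de Rham complex of $V(!H)\to V(*H)$, see \cite[Ch.\,5]{Mo3}. For generic $\la$, the module $M^\la$ is the minimal extension of the bundle obtained from $V$ by dividing the irregular values by $1+|\la|^2$ \cite[Ch.\,11--12]{Mo2}. This operation does not change $L^\rd$ or $L^\md$.

These perverse sheaves are constructible for the natural stratification of $(X,H)$. In fact the characteristic variety can be computed after formal completion at a point. There $V$ is a direct sum of connections each of which, in suitable coordinates, involves only the variables defining $H$.
\msn
(L3) Let $p\in H$, with $H=\{z_1\cdots z_l=0\}$ near $p$. Let $I$ be the set of irregular values at $p$, multiplied by $-(1+|\la|^2)/\la$, and assume $I\ne\{0\}$. Each nonzero $a\in I$ is a unit divided by a monomial, and these monomials are totally ordered. Let $z^m=z_1^{m_1}\cdots z_k^{m_k}$ be the largest, with all $m_i>0$. Put
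$$D:=\{z_1\cdots z_k=0\},\qquad c(a):=(z^ma)(p)\in\C.$$
Let $\Xh$ be the real blow-up along the components of $D$, and $\TT\cong(S^1)^k$ its fiber over $p$. For $y\in\TT$, write $c'<_yc$ if $\re((c'-c)z^{-m})<0$ in the direction $y$.

The reduction theorem and the norm estimate \cite[Thm.\,11.2.2 and \S11.7]{Mo2} give the following. For each $c\in c(I)$ there is an unramifiedly good wild harmonic bundle near $p$, with irregular values $\{a\mid c(a)=c\}$. Its local system $L^c$ is the corresponding graded piece of the Stokes filtration of level $m$. Near each $y\in\TT$ this filtration has a flat splitting
$$\textstyle\bigoplus_cL^c\cong L\leqno(2.1.1)$$
under which the metrics are mutually bounded. Two splittings differ by $1+u$, where the block $u_{c'c}:L^c\to L^{c'}$ vanishes unless $c'<_yc$.

Iterating, we get near each $y$ a flat isomorphism $L^c\cong\bigoplus_{c(a)=c}L_a$ with mutually bounded metrics. Here $L_a$ is the local system of a tame harmonic bundle, with norm
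$$|v|=e^{\re a}\,|v|_{\rm tame}.\leqno(2.1.2)$$
By Simpson's estimate for the Higgs field \cite{Mo1}, the functions $z_i\dd_{z_i}\log|v|_{\rm tame}$ $(i\le l)$ are uniformly bounded for nonzero flat sections $v$.
\msn
{\bf 2.2.~The parts with a maximal pole.} In the notation of (L3), let $\Rc\subset\A$ be the subcomplex of those $\alpha$ for which $z^{-Nm}\alpha$ and $z^{-Nm}d\alpha$ are locally $L^2$ for all $N$. The same condition defines a complex $\Rc$ on $\Xh$. This complex is fine. (The analogue of $\A$ on $\Xh$ is not, because $d\arg z_i$ is unbounded.)

If $c(a)\ne0$, let $W_a\subset\Xh$ be the union of $X\setminus D$ and the boundary points at which $\cos(\arg a)<0$. Let $j:X\setminus D\to\Xh$ be the inclusion.
\msn
{\bf Lemma 2.2.} {\it {\rm(i)} For $c\ne0$, the complex $\A(L^c)/\Rc(L^c)$ is acyclic near $p$.

{\rm(ii)} Assume $c(a)\ne0$, and let $F$ be one of $\Cc^\rd(L_a)$, $\Rc(L_a)$, $\Cc^\md(L_a)$ on $\Xh$. Then $F$ is acyclic at the points outside $W_a$, and $F\to Rj_*j^*F$ is an isomorphism on $W_a$.}
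\msn
{\it Proof.} We use families of maps $\Phi_t$ and the homotopy operators $\int\Phi_t^*\iota_{\dot\Phi_t}dt$, where coefficients are moved by parallel transport. Multiplying $z_1$ by a unit, we may assume $a=z^{-m}$; in (i) we choose any $a$ with $c(a)=c$. Write $\log z_i=-x_i+\sqrt{-1}\,\vartheta_i$ for $i\le l$. The Poincar\'e metric in this variable is $(dx_i^2+d\vartheta_i^2)/x_i^2$.

(i) For $t\in[0,1]$, let $\Phi_t$ multiply $z_1$ by $(1+t|a|^{1/2}a^{-1})^{-1/m_1}$. Then $a\circ\Phi_t=a+t|a|^{1/2}$. In logarithmic coordinates, $\Phi_t-{\rm id}$ involves only $z_1,\dots,z_k$, and it is $O(|a|^{-1/2})$ together with its first derivatives. Since $x_i\le\log|a|$ for $i\le k$, the $\Phi_t$ are uniformly bi-Lipschitz with bounded velocity. They extend by the identity on $D$.

If $c(b)=c$, then $b/a$ is holomorphic with value $1$ at $p$. So $\re b$ increases by at least $t|a|^{1/2}/2$ under $\Phi_t$, near $p$. By (2.1.2) the homotopy operator preserves $\A$ and $\Rc$, and $\Phi_1^*$ gains a factor $\exp(-|a|^{1/2}/2)$. Hence $\Phi_1^*\A\subset\Rc$, and the identity of $\A/\Rc$ is null-homotopic.

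(ii) For $\Cc^\rd$ and $\Cc^\md$ this follows from (L2) and (2.1.2). For $\Rc$, take a boundary point $y$ and a small box around it in the above coordinates. There are three cases.

Suppose $\cos(\arg a)>0$ at $y$. Choose $i\le k$ with $z_i(y)=0$, and use $\Phi_t:x_i\mapsto x_i+t$ for $t\ge0$. The Poincar\'e metric and the tame norm are distorted by $O(e^{Ct})$. The function $|a|$ increases, and $\re a$ increases by at least $\delta(e^t-1)$ for some $\delta>0$. So the norm of $\Phi_t^*$ is $O(\exp(Ct-\delta e^t))$ for each weight $|a|^N$. Integration over $[0,\infty)$ contracts the complex.

Suppose $\cos(\arg a)=0$ at $y$. Rotate $\vartheta_1$ by a small angle in the direction in which $\re a$ increases. The pullbacks and the homotopy operator are bounded. A closed germ at $y$ is thus cohomologous to the pullback of a closed germ at a point of the first kind, and so it is exact.

Suppose $\cos(\arg a)<0$ at $y$. Let the box be given by $x_i>R$ in those variables $z_i$ $(i\le k)$ which vanish at $y$. Choose a smooth $r:(R,\infty)\to(R,R+2)$ with $r(x)=x$ for $x\le R+1$ and $C^{-1}x^{-2}\le r'\le1$. Let $\Phi_t$ replace each of these $x_i$ by $(1-t)x_i+t\,r(x_i)$, and let $s\ge0$ be the total decrease of the $x_i$. The velocity is $O(e^{Cs})$, and so are the distortions of the Poincar\'e metric, of the tame norm and of $|a|^N$. On the other hand $\re a$ increases by at least $\delta(e^s-1)$. So the $\Phi_t^*$ and the homotopy operator are bounded. The image of $\Phi_1$ stays away from the boundary. Hence $\Phi_1^*$ is a homotopy inverse of the restriction from the box to its part outside $D$. This proves the lemma.
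\msn
{\bf 2.3.~Proof of Theorem 2.1.} We have $\Cc^\rd\subset\A\subset\Cc^\md$ on $X$. Let $i_S:S\to X$ be the stratum through a point $p$, of codimension $l$. We first show
$$\Hc^q(\A/\Cc^\rd)_p=0\ \ (q\ge l),\qquad\Hc^q\bigl(i_S^!(\Cc^\md/\A)\bigr)_p=0\ \ (q<l).\leqno(2.3.1)$$
If $I=\{0\}$, this follows from (L1), since $\Cc^\rd$ and $\Cc^\md$ then compute the extension of $L$ by zero and its full direct image. Otherwise we argue by induction on the cardinality of $I$. So (2.3.1) holds for $L^0$, which is understood to be zero if $0\notin c(I)$.

Glue the splittings (2.1.1) by a partition of unity on $\Xh$. A block $u_{c'c}$ of a transition map near $y$ is flat and bounded. Compare its norm at a point with its norm at the point where $z_1$ is doubled. By (2.1.2) we find that it is $O(\exp(-\delta|z^{-m}|))$. The glued map therefore identifies $L$-valued forms with $\bigoplus_cL^c$-valued forms, with mutually bounded norms. The differential becomes $d+\epsilon$, where
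$$\epsilon=O(\exp(-\delta|z^{-m}|)),\qquad\epsilon_{c'c}=0\ \hbox{ near $y$ unless }c'<_yc.\leqno(2.3.2)$$
In particular $\epsilon\A\subset\Rc$. Hence $\A':=\A(L^0)\oplus\bigoplus_{c\ne0}\Rc(L^c)$ is a subcomplex of $\A$. The quotient is acyclic by Lemma~2.2\,(i), so we may replace $\A$ by $\A'$ in (2.3.1).

Let $K$ be the stalk at $p$ of $\A'/\Cc^\rd$ in the first case. In the second case let it be the stalk of ${\rm Cone}(F\to j_{S*}j_S^*F)[-1]$, where $F=\Cc^\md/\A'$ and $j_S:X\setminus S\to X$ is the inclusion. As all the sheaves are fine, $K$ computes the group in question. As a graded vector space,
$$K=K^0\oplus\bigoplus_{c\ne0}\Gamma(\TT,\K^c).$$
Here $K^0$ is the same complex for $L^0$, and $\K^c$ is the complex of fine sheaves on $\TT$ obtained by the same construction on $\Xh$ from $\Cc^\rd(L^c)\subset\Rc(L^c)\subset\Cc^\md(L^c)$.

Let $K_<$ consist of the elements of $\bigoplus_{c\ne0}\Gamma(\TT,\K^c)$ whose $c$-component is supported in the open set $\{y\mid c<_y0\}$ for each $c$. Put $K_\le:=K_<\oplus K^0$. By (2.3.2) these are subcomplexes, and $K_\le/K_<=K^0$ as complexes. Each of $K_<$ and $K/K_\le$ is the complex of global sections of a complex of fine sheaves on $\TT$. Again by (2.3.2), the stalks of these two complexes of sheaves have finite filtrations with graded pieces of the form $\K^c_y$. Since $\TT$ has dimension $k$, it is enough to prove
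$$H^q(\K^c_y)=0\quad\hbox{for $q\ge l-k$ in the first case, and for $q<l$ in the second.}\leqno(2.3.3)$$

For this we may replace $L^c$ by $L_a$, with $a=z^{-m}$. Near $y$ the space $\Xh$ is the product of $\R_{\ge0}^k\times\R^k$ and a polydisk $\Delta^{n-k}$, and $W_a=W\times\Delta^{n-k}$. Outside $D$ the metric of $L_a$ is locally comparable with a tame one. By Lemma~2.2\,(ii) and (L1), the relevant quotient complex is $\C_W\boxtimes G$. Here $\C_W$ is the extension by zero, and $G$ is the corresponding quotient for the intersection complex of a local system on $\Delta^{n-k}$ minus $l-k$ coordinate hyperplanes. So $G$ satisfies (2.3.1) with $l-k$ in place of $l$. This gives the first case of (2.3.3).

The complement of $W$ is the product of $\dd(\R_{\ge0}^k)\cong\R^{k-1}$ with a closed subset of $\R^k$ which is locally empty, a half-space or the whole space. The constant sheaf on $\R_{\ge0}^k\times\R^k$ has no local cohomology along $\{0\}\times\R^k$. Hence the local cohomology of $\C_W$ along $\{0\}\times\R^k$ is concentrated in degree $k$. The K\"unneth formula now gives the second case of (2.3.3), and (2.3.1) is proved.

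Consider the perverse $t$-structure obtained by gluing along the strata, which is defined without any constructibility assumption \cite[2.1.3]{BBD}. By (2.3.1), in the triangle
$$(\A/\Cc^\rd)[n]\to(\Cc^\md/\Cc^\rd)[n]\to(\Cc^\md/\A)[n]\buildrel{+1}\over\to$$
the first term lies in degrees $\le-1$ and the third in degrees $\ge0$. So the first term is the truncation $\tau_{\le-1}$ of the second. By (L2) this is the kernel of $\Cc^\rd[n]\to\Cc^\md[n]$, shifted by $1$. Therefore $\A[n]$ is the quotient of $\Cc^\rd[n]$ by this kernel, which is $\DR(M^\la)$. This finishes the proof of Theorem~2.1.
\msn
{\bf Corollary 2.3.} {\it If $X$ is compact and $\ell$ is a K\"ahler class, then the maps
$$\ell^k:H^{-k}(X,\DR(M^\la))\to H^k(X,\DR(M^\la))\qquad(k>0)$$
are bijective.}
\msn
{\it Proof.} Choose a complete K\"ahler form $\om_P$ of Poincar\'e type on $U$ which differs from a K\"ahler form in $\ell$ by the differential of a bounded form, see (4.1.1) below. It acts on $L^2$-cohomology as $\ell$. By Theorem~2.1 the $L^2$-cohomology is finite-dimensional, so it is represented by $L^2$ harmonic forms. Multiplying $(p,q)$-forms by $\la^p$, we may use the operator $\db_E+\theta+\la(\dd_E+\theta^\dagger)$ as the differential. By the K\"ahler identities for harmonic bundles, its Laplacian commutes with $\om_P\wedge$ and its adjoint. The assertion follows from the pointwise Lefschetz isomorphism.

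\sect{3. Proof of Theorem 1}
In this section we show that irregular singularities produce fibrations, and then complete the induction on the dimension of the support.
\msn
{\bf 3.1.~Fibrations.} The {\it eigenforms} of a harmonic bundle are the eigenvalues of its Higgs field. They are multivalued $1$-forms in general.
\msn
{\bf Lemma 3.1.} {\it Let $X$ be a connected compact K\"ahler manifold of dimension $n$. Let $E$ be an unramifiedly good wild harmonic bundle on $(X,H)$ whose eigenforms are single-valued meromorphic forms on $X$. If $E$ is not tame, then either $X$ has a nonconstant meromorphic function, or the image of its Albanese map has dimension different from $0$ and $n$.}
\msn
{\it Proof.} Locally each eigenform is the sum of $da$ and a logarithmic form, where the irregular value $a$ is unique modulo holomorphic functions. So it defines a global section of $\OO_X(*H)/\OO_X$. Since $E$ is not tame, this section is nonzero for some eigenform $\theta_1$.

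Assume that all meromorphic functions are constant. If the Albanese image is a point, then $H^1(X,\OO_X)=0$. The section then lifts to a nonconstant meromorphic function, a contradiction. If the image has dimension $n$, there are $n$ holomorphic $1$-forms which are generically independent. The form $\theta_1$ is a linear combination of them with meromorphic, hence constant, coefficients. So $\theta_1$ is holomorphic, again a contradiction.
\msn
{\bf 3.2.~Reduction to single-valued eigenforms.} We argue by induction on the dimension $n$ of the support, the case $n=0$ being trivial. By (T2) and (T4), it is enough to show that a polarized module $\T$ with compact strict support $Z$ of dimension $n$ is Lefschetz.

Any projective modification of $Z$ is dominated by a sequence of blow-ups of the ambient manifold along smooth centers, nowhere dense in the strict transforms of $Z$. By Proposition~1.3 we may thus assume that $Z$ is smooth, and then that $X=Z$ and $\T$ comes from a good wild harmonic bundle on $(X,H)$.

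For large $e$, the closure $\Sigma$ of the spectral variety in the total space of $\Omega^1_X(eH)$ is finite over $X$. Let $r$ be its degree. Choose a component $Z'$ of the $r$-fold fiber product of $\Sigma$ over $X$ which dominates $X$ and lies in no diagonal. It is a compact subvariety of the vector bundle $\Omega^1_X(eH)^{\oplus r}$, which we regard as an open subset of its projective completion $\pi:X'\to X$.

If $\om$ is a K\"ahler form on $X$ and $|v|$ a hermitian norm on this bundle, then $\pi^*\om+\ep\,dd^c|v|^2$ is K\"ahler near $Z'$ for small $\ep>0$. Let $\T'$ be the transform of $\T$ on $Z'$. We have $\pi^j_\dagger\T'=0$ for $j\ne0$ by finiteness, and $\T$ is a direct factor of $\pi^0_\dagger\T'$. So $\T$ is Lefschetz if $\T'$ is.

Apply Proposition~1.3 again to resolve $Z'$. We may now assume that the harmonic bundle is good with single-valued eigenforms. It is then unramifiedly good. If $X$ has nonconstant meromorphic functions, we may also assume that one of them is a morphism to $\PP^1$.
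\msn
{\bf 3.3.~End of the proof.} If the harmonic bundle is tame, $\T$ is Lefschetz by \cite[Thm.\,1.6]{Mo5}. If $n=1$, this follows from (T1). In the remaining case, Lemma~3.1 gives a morphism $f:X\to B$ with $0<\dim f(X)<n$, where $B$ is $\PP^1$ or a complex torus.

Let $\eta$ and $\ell_B$ be K\"ahler classes on $X$ and $B$. We have $\HL(f,\T,\eta)$ by (T4), and the inductive hypothesis applies to the $f^j_\dagger\T$. By Lemma~1.2, $\HL(\T,\ell_0)$ holds for the K\"ahler class $\ell_0=f^*\ell_B+\ep\eta$ with $\ep$ small. In particular the $H^j(X,\T)$ are pure twistor structures, and their fibers at $\la$ are the $H^j(X,\DR(M^\la))$.

Let $\ell$ be any K\"ahler class. Then (1) is a morphism between pure twistor structures of the same weight. It is bijective at a generic $\la$ by Corollary~2.3, so it is an isomorphism. This holds all along the segment from $\ell_0$ to $\ell$. The hermitian forms on the primitive parts thus form a continuous non-degenerate family. They are positive at $\ell_0$, and hence at $\ell$. This finishes the proof of Theorem~1.

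\sect{4. Harmonic metrics on simple meromorphic flat bundles}
In this section we construct pluriharmonic metrics directly on K\"ahler manifolds of any dimension, and deduce Theorems 2 and 3.
\msn
{\bf 4.1.~A model metric.} Let $(X,\om)$ be a connected compact K\"ahler manifold of dimension $n$. Let $H=\bigcup H_j$ be a divisor with simple normal crossings, and $U:=X\setminus H$. Choose norms on the $\OO_X(H_j)$ such that the canonical sections $s_j$ satisfy $-\log\|s_j\|\ge1$. For small $\ep>0$ put
$$\rho:=\textstyle\sum_j\log(-\log\|s_j\|),\qquad\om_P:=\om-\ep\,dd^c\rho.\leqno(4.1.1)$$
This is a complete K\"ahler metric of Poincar\'e type with finite volume. All norms of forms, and the Laplacian $\Delta$, refer to $\om_P$. We need three properties.

The forms $d\rho$ and $dd^c\rho$ are bounded. So there are cut-off functions $\chi_k=\chi(\rho-k)$ with $d\chi_k$ and $dd^c\chi_k$ uniformly bounded and with supports leaving every compact subset. Next, $\Delta\rho\le-1$ outside a compact subset if $\ep$ is small. Indeed, $dd^c\rho$ is the sum of a form which is $O(\om)$ and a semi-negative form whose trace near $H$ is at most $-C^{-1}\ep^{-1}$. Finally, the Poincar\'e inequality $\|u-\bar u\|_{L^2}\le C\|du\|_{L^2}$ holds, where $\bar u$ is the mean. This is because the $L^2$-cohomology with constant coefficients is finite-dimensional, so that $d$ has closed range.

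Let $(V,\nabla)$ be a meromorphic flat bundle on $(X,H)$ with a good Deligne--Malgrange lattice \cite[Ch.\,2]{Mo2}. For a metric $h$ on $V|_U$, write $\nabla=D+\Psi$ with $D$ unitary and $\Psi$ self-adjoint, and $\Psi=\theta+\theta^\dagger$ by type. We put $\db:=\nabla^{0,1}$. The Chern connection of $(V,\db,h)$ is $\nabla^h=\nabla-2\theta$. Its curvature $R$ and its $(1,0)$-part $\dd_h$ satisfy
$$R=-2\,\db\theta=2\,\dd_h\theta^\dagger,\qquad\dd_h\theta=-2\,\theta\wedge\theta.\leqno(4.1.2)$$
\msn
{\bf Proposition 4.1.} {\it There are a metric $h_0$ on $V|_U$, locally mutually bounded with the metrics {\rm(4.1.4)} below, and a smooth endomorphism $B$ of $V|_U$, such that the following forms associated with $h_0$ are bounded:
$$R,\quad\theta\wedge\theta,\quad[\theta,\theta^\dagger],\quad\tr(\theta\wedge\theta\wedge\theta^\dagger),\quad\theta-\theta^\dagger-\sqrt{-1}\,\nabla^{h_0}B.$$}
\msn
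{\it Proof.} Near $p\in H$ we pass to a cover, ramified to a fixed order along each component of $H$, on which $V$ is unramified. This does not change the quasi-isometry class of the Poincar\'e metric. Let $\Lambda$ be the Deligne--Malgrange lattice on the cover. Its completion at $p$ has a frame in which $\nabla=d+\Gamma$, where
$$\Gamma=\bigoplus_\iota\Bigl(da_\iota+\sum_j(\alpha_{\iota,j}+N_j)\frac{dz_j}{z_j}\Bigr).\leqno(4.1.3)$$
Here $\iota$ runs over distinct pairs $(a_\iota,\alpha_\iota)$ with $0\le\re\alpha_{\iota,j}<1$, and the $N_j$ are commuting constant nilpotent matrices preserving the blocks. We say that $\iota$ and $\kappa$ {\it agree along} $H_j$ if $a_\iota-a_\kappa$ has no pole along $H_j$ and $\alpha_{\iota,j}=\alpha_{\kappa,j}$. Let $J(\iota,\kappa)$ be the set of $j$ along which they do not agree.

The {\it structure operators} along $H_j$ are $N_j$ and the projectors onto the sums of blocks which agree along $H_j$. They extend to canonical flat endomorphisms of the completion of $\Lambda$ along $H_j$; in particular they converge modulo any power $z_j^\nu$. For the decomposition by the polar part $a$ along $H_j$, this is \cite[\S2.4]{Mo2}. On each summand, the remaining operators modulo $z_j^\nu$ are polynomials in $\nabla_{z_j\dd_j}-z_j\dd_ja$, by Jordan decomposition. So they are meromorphic, and they are holomorphic because they preserve the completed lattice.

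Fix a large $\nu$, and consider the following conditions on a map $g:\OO^r\to\Lambda$, where $r$ is the rank. For each $j$, it intertwines the constant and the canonical structure operators along $H_j$ modulo $z_j^\nu$; and $\nabla\circ g-g\circ(d+\Gamma)$ has no pole. These conditions are $\OO$-linear, and they have an invertible formal solution at $p$. By flatness of completion they have an invertible convergent solution. In the resulting holomorphic frame we have $\nabla=d+\Gamma+\Omega$ with $\Omega$ holomorphic. The canonical operators are flat, so $\Omega$ commutes with the constant structure operators along $H_j$ modulo $z_j^{\nu-\nu_0}$, where $\nu_0$ depends only on the pole orders. In this frame, with $x_j:=-\log|z_j|$ and multi-indices $\mu$, define
$$h_p(v,v):=\sum_\iota\ \prod_j|z_j|^{2\re\alpha_{\iota,j}}\sum_{\mu}x^{2\mu}\,|N^\mu v_\iota|^2.\leqno(4.1.4)$$
The sum over $\mu$ is finite, and the $x_jN_j$ are bounded for $h_p$. The matrix $\sum_\mu x^{2\mu}(N^\mu)^*N^\mu$ has bounded logarithmic derivatives of orders $1$ and $2$ in the Poincar\'e metric. So $h_p$ has bounded curvature.

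Call a matrix-valued form $u$ {\it controlled} if
$$|u_{\iota\kappa}|=O\Bigl(\textstyle\prod_{j\in J(\iota,\kappa)}|z_j|^{\nu'}\Bigr)$$
for all $\iota,\kappa$, with an exponent $\nu'$ that tends to infinity with $\nu$. We use the same term for maps between two such frames near a common point, counting only the components $H_j$ through that point. Products and adjoints of controlled forms are controlled. By the Cayley--Hamilton theorem, so is the inverse of a controlled endomorphism, if it is bounded.

A holomorphic matrix $u$ which intertwines the structure operators modulo $z_j^{\nu-\nu_0}$ for all $j$ is controlled. Indeed,
$$N^\mu u=\sum_{\mu'\le\mu}\binom{\mu}{\mu'}({\rm ad}\,N)^{\mu'}(u)\,N^{\mu-\mu'},$$
and the $(\iota,\kappa)$-block of $({\rm ad}\,N)^{\mu'}(u)$ is divisible by $z_j^{\nu-\nu_0}$ whenever $\mu'_j>0$ or $j\in J(\iota,\kappa)$. This absorbs $x^{\mu'}$ and the ratio of the weights. Thus $\Omega$ is controlled, and so is the transition matrix $g$ between two frames. In particular the $h_p$ are mutually bounded on overlaps. Put
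$$\sigma_p:=\bigoplus_\iota\Bigl(da_\iota+\sqrt{-1}\sum_j\im\alpha_{\iota,j}\frac{dz_j}{z_j}\Bigr),\qquad B_p:=\bigoplus_\iota\Bigl(\im a_\iota+\sum_j\im\alpha_{\iota,j}\log|z_j|\Bigr).$$
Then $\nabla^{h_p}B_p=\im\sigma_p$, and $2\theta(h_p)-\sigma_p$ is controlled. The difference of the $\iota$- and $\kappa$-entries of $\sigma_p$ or $B_p$ is singular only along the $H_j$ with $j\in J(\iota,\kappa)$, with bounded order. The same is true for entries taken from two frames. Hence commutators of controlled forms with $\sigma_p$, $\bar\sigma_p$, $B_p$ are controlled, and so are $\sigma_{p'}g-g\sigma_p$ and $B_{p'}g-gB_p$. Since $g$ is flat, its Chern derivative is $-2(\theta(h_{p'})g-g\,\theta(h_p))$, which is controlled.

Average $h_p$ and $B_p$ over the Galois group of the cover; the translates are of the same type. Then glue them by a finite partition of unity $(\varphi_p)$ on $X$, using any metric and $B_p=0$ away from $H$. This defines $h_0$ and $B$. In the frame at $p$ we have $h_0=h_p(P\,\cdot\,,\cdot)$, where $P$ is a convex combination of matrices $g^\dagger g$. By the above, $P$, $P^{-1}$ and $\dd P$ are controlled, and $\db\dd P$ is bounded. So $R$ is bounded, and
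$$\theta=\tfrac12\sigma_p+u,\qquad\theta^\dagger=\tfrac12\bar\sigma_p+u'$$
with $u,u'$ controlled. The bounds for $\theta\wedge\theta$ and $[\theta,\theta^\dagger]$ follow. The bound for the cubic trace follows from the identities $\tr([\sigma_p,u]\wedge\bar\sigma_p)=0$ and $2\tr(u\wedge u\wedge\bar\sigma_p)=\tr(u\wedge[u,\bar\sigma_p])$. Finally, the differences $B_{p'}-B_p$ are bounded, and so is $\sqrt{-1}\,\nabla^{h_0}B_p-(\theta-\theta^\dagger)$ for each $p$. This gives the last bound, and the proposition is proved.
\ms
We note two consequences. Let $\tau:=D^*\Psi$ be the tension field of $h_0$, and put $e(h):=\sqrt{-1}\,\tr(\theta\wedge\theta^\dagger)$ for any metric $h$. Then
$$\tau\hbox{ is bounded},\qquad\int_U\tr\tau\ \om_P^n=0,\leqno(4.1.5)$$
$$\lim_{k\to\infty}\int_Udd^c\chi_k\wedge e(h_0)\wedge\om_P^{n-2}=0\qquad(n\ge2).\leqno(4.1.6)$$
Indeed, $\tau$ is a linear combination of the contractions of $R$ and $[\theta,\theta^\dagger]$ with $\om_P$. Its trace is a multiple of the contraction of $d\tr(\theta-\theta^\dagger)$, and $\tr(\theta-\theta^\dagger)$ is exact up to a bounded form. By (4.1.2), the form $d^ce(h_0)$ is a constant multiple of $\tr((\theta-\theta^\dagger)\wedge R)$ up to a bounded form. By the Bianchi identity, it is then a multiple of $d\tr(BR)$ up to a bounded form. Both integral identities now follow from Stokes' formula with the cut-offs $\chi_k$, since the volume is finite.
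\msn
{\bf 4.2.~Existence of a harmonic metric.} We shall prove the following.
\msn
{\bf Theorem 4.2.} {\it If $V$ is simple, then $V|_U$ has a pluriharmonic metric $h=h_0e^s$ with $|s|\le C(1+\rho)$. The harmonic bundle so obtained is $\iR$-wild, and $V$ is its sheaf of holomorphic sections of moderate growth for $\la=1$.}
\ms
We first find a harmonic metric, adapting the destabilization argument of Uhlenbeck--Yau \cite{UY} and Simpson \cite{Si}. Let $s$ be a self-adjoint endomorphism with eigenvalues $s_1\ge\dots\ge s_r$, and put $h_t:=h_0e^{ts}$. We have $\dot\Psi_t=[\Psi_t,s]-\frac12\nabla s$. For a real tangent vector $\xi$, this gives
$$\frac{d}{dt}|\Psi_t(\xi)|^2=-\tr(\Psi_t(\xi)\nabla_\xi s),\qquad\frac{d^2}{dt^2}|\Psi_t(\xi)|^2=\frac12|\nabla_\xi s|^2_{h_t}.\leqno(4.2.1)$$
In an $h_0$-orthonormal eigenbasis of $s$, put
$$Q(s):=\int_0^1|\nabla s|^2_{h_t}\,dt=\sum_{a,b}\frac{e^{s_a-s_b}-1}{s_a-s_b}\,|(\nabla s)_{ab}|^2\ \ge\ \sum_a|ds_a|^2,$$
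where the quotient is $1$ if $s_a=s_b$.

Exhaust $U$ by relatively compact smooth domains $U_i$. On $U_i$ there is a harmonic metric $h_0e^{s^{(i)}}$ with $s^{(i)}=0$ on the boundary \cite{Ha}, \cite{Do}. Extend $s^{(i)}$ by zero. Integrating (4.2.1), we get $\int Q(s^{(i)})=2\int\langle\tau,s^{(i)}\rangle$. By (4.1.5), this identity is preserved if we add a constant scalar to $s^{(i)}$. We choose the constant so that $\int\tr s^{(i)}=0$. Then
$$\int_UQ(s^{(i)})\le C\,l_i,\qquad l_i:=\|s^{(i)}\|_{L^2}.\leqno(4.2.2)$$

We claim that the $l_i$ are bounded. Suppose $l_i\to\infty$, and put $u_i:=s^{(i)}/l_i$. By (4.2.2) and the Poincar\'e inequality, along a subsequence the eigenvalues of $u_i$ converge in $L^2$ and almost everywhere to constants $c_a$. Their sum is zero and they are not all zero. So there is an interval $[c-2\delta,c+2\delta]$ which contains no $c_a$ and has some $c_a$ on each side. Writing $v_{ab}$ for the differences of the eigenvalues of $u_i$, we can restate (4.2.2) as
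$$\int_U\sum_{a,b}\frac{e^{l_iv_{ab}}-1}{v_{ab}}\,|(\nabla u_i)_{ab}|^2\le C.\leqno(4.2.3)$$
For $l_i\ge1$ the coefficient is at least $C^{-1}(1+|v_{ab}|)^{-1}$. It is at least $l_i$ if $v_{ab}>0$.

Let $\phi$ be a smooth function equal to $1$ on $(-\infty,c-\delta]$ and to $0$ on $[c+\delta,\infty)$, and put $\pi_i:=\phi(u_i)$. The entries of $\nabla\pi_i$ are those of $\nabla u_i$ multiplied by the divided differences of $\phi$, which are $O((1+|v_{ab}|)^{-1})$. So the $\nabla\pi_i$ are bounded in $L^2$. A subsequence of the $\pi_i$ converges almost everywhere, and weakly in $W^{1,2}_{\rm loc}$, to an orthogonal projector $\pi$. Its rank is constant and different from $0$ and $r$, and $\nabla\pi\in L^2$. By (4.2.3), the block of $\nabla\pi_i$ which maps the eigenspaces below $c-\delta$ to those above $c+\delta$ tends to zero in $L^2$. Hence $(1-\pi)(\nabla\pi)\pi=0$. In a flat frame, the image of $\pi$ is then a $W^{1,2}$ map to a Grassmannian with zero derivative. So it is a flat subbundle $V_1\subset V|_U$.

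This subbundle extends meromorphically; compare \cite[\S10]{Si}. By Fubini's theorem, $\db\pi$ is $L^2$ on almost every disk transversal to the smooth part of $H$. On such a punctured disk, the curvature of $\det V_1$ is integrable and bounded above by $C\om_P$, by the Gauss--Codazzi formula. Its logarithmic potential shows that $\det V_1$ has a holomorphic generator of moderate growth there. By (4.1.4) this generator is a meromorphic section of an exterior power of $V$. So the ratios of the Pl\"ucker coordinates of $V_1$ are meromorphic on almost all the disks. By Levi's extension theorems \cite{Siu} they extend meromorphically across the smooth part of $H$, and then across its singular locus. We get a nonzero proper meromorphic flat subbundle of $V$. This contradicts simplicity, and the claim follows.

On $U_i$ we have $\Delta|s^{(i)}|\ge-C$, since $|s^{(i)}|$ is the distance between a harmonic map and a map with bounded tension, with values in a space of non-positive curvature. So the $s^{(i)}$ are locally uniformly bounded. By the interior gradient estimate \cite{Ch}, a subsequence converges to a harmonic metric $h=h_0e^s$ on $U$ with
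$$s\in L^2,\qquad Q(s)\in L^1,\qquad\Delta|s|\ge-C.\leqno(4.2.4)$$
\msn
{\bf 4.3.~Proof of Theorem 4.2.} We show that $h$ is pluriharmonic, which is automatic for $n=1$. By (4.2.1) and Taylor's formula,
$$e(h)=e(h_0)-\tfrac{\sqrt{-1}}{2}\bigl(\tr(\nabla^{1,0}s\wedge\theta^\dagger)+\tr(\theta\wedge\nabla^{0,1}s)\bigr)+O(Q(s)),$$
where $\theta$ refers to $h_0$. The forms $\nabla^{0,1}\theta=-R/2$ and $\nabla^{1,0}\theta^\dagger=R/2+2[\theta,\theta^\dagger]$ are bounded. So the middle term is $O(|s|)$ modulo the images of $\dd$ and $\db$. By (4.2.4), the difference $e(h)-e(h_0)$ is integrable modulo these images. With (4.1.6) we get
$$\lim_{k\to\infty}\int_U\chi_k\,dd^ce(h)\wedge\om_P^{n-2}=\lim_{k\to\infty}\int_Udd^c\chi_k\wedge e(h)\wedge\om_P^{n-2}=0.$$
By the Siu--Sampson formula \cite{Sam}, \cite{Co}, the form $dd^ce(h)\wedge\om_P^{n-2}$ of a harmonic metric has a fixed sign, and it vanishes identically only if the metric is pluriharmonic. So $h$ is pluriharmonic.

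For large $C_1$ and then large $C_2$, the function $\max(|s|-C_1\rho-C_2,0)$ is subharmonic, by (4.2.4) and the bound on $\Delta\rho$. It is $L^2$ and vanishes on a nonempty open set, so it is zero by \cite{Ya}. Thus $|s|\le C(1+\rho)$. In other words, $h$ is comparable with (4.1.4) up to powers of the $x_j$. In particular $V$ is the sheaf of sections of moderate growth.

Being pluriharmonic, $h$ is also harmonic for the Euclidean metric of a coordinate chart. On a ball whose radius is half the distance of its center to $H$, the diameter of the image of the harmonic map has moderate growth. So the Higgs field of $h$ has moderate growth by \cite{Ch}, and its characteristic polynomial is meromorphic. By \cite[Thm.\,2.19]{Mo4} the harmonic bundle becomes good after a modification, so it is wild.

Pull back (4.1.3--4) to any curve germ not contained in $H$. We see that the growth filtration of $h$ is the Deligne--Malgrange filtration, whose weights are given by the real parts of the formal exponents. This applies to curves transversal to the boundary of the good model. For a KMS-value $(b,\beta)$ of the Higgs bundle, the weight and the exponent at $\la=1$ are $b+2\re\beta$ and $\beta-b-\bar\beta$. So the condition says exactly that $\re\beta=0$. This finishes the proof of Theorem~4.2.
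\msn
{\bf 4.4.~Proof of Theorems 2 and 3.} We recall some local facts from \cite[\S4.5 and \S19.4]{Mo2}. For $T>0$, multiplying the irregular values by $T$ while keeping the Stokes filtrations defines an autoequivalence $V\mapsto V^{(T)}$ of good meromorphic flat bundles. Let $\T$ be a polarized $\iR$-wild module with strict support $Z$. On a good model of $Z$, let $V$ be the sheaf of moderate sections of its harmonic bundle at $\la=1$. Then the $\D$-module underlying $\T$ is the minimal extension of $V^{(1/2)}$ to $Z$. That is, it is the largest subquotient of the direct image of $V^{(1/2)}$ with no submodule or quotient of smaller support. It is simple or semisimple if and only if $V$ is.

Let $M$ be simple with support $Z$. By Kedlaya's resolution of turning points for analytic varieties \cite{Ke}, $M$ is the minimal extension of a simple good meromorphic flat bundle $V'$ on a projective resolution of $Z$. This resolution is a compact K\"ahler manifold. Apply Theorem~4.2 to $V'^{(2)}$. By (T2) we get a polarized $\iR$-wild module whose underlying $\D$-module is $M$.

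Conversely, let $V$ come from $\T$ as above, on a compact K\"ahler good model. Let $\varphi:V_1\to V$ be the inclusion of a simple subobject, and give $V_1$ the metric of Theorem~4.2. Then $\varphi$ is a flat section of a harmonic bundle, so $\log|\varphi|$ is plurisubharmonic on $U$. Since $\varphi$ preserves the Deligne--Malgrange filtrations, $|\varphi|=O(|z_j|^{-\ep})$ for all $\ep>0$ at the smooth points of $H$. Hence $\log|\varphi|$ extends to a plurisubharmonic function on the compact model, and is constant.

The Laplacian of $|\varphi|^2$ is a positive multiple of $|\Psi\varphi|^2$, so $\Psi\varphi=0$. Thus $\varphi$ is parallel for the unitary connections as well. It follows that $(\varphi^\dagger\varphi)^{-1}\varphi^\dagger$ is a flat retraction of constant norm, and it is therefore meromorphic. So every simple subobject of $V$ is a direct factor, and $V$ is semisimple. This proves Theorem~2.

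In the situation of Theorem~3, let $\T$ be a polarized $\iR$-wild module with underlying $\D$-module $M$. By Theorem~1 the $f^j_\dagger\T$ are polarizable $\iR$-wild modules. They are strict, so their underlying $\D$-modules are the $\Hc^jf_+M$. These are semisimple by Theorem~2 applied to $Y$. The hard Lefschetz property is the specialization of (1) at $\la=1$, and it implies (2) by \cite{De}. This completes the proof of Theorem~3.

\end{document}
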